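\documentclass{article}

\begin{document}

\title{The birational classification of closed $G_{2}$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bH}{{\bf H}}
\newcommand{\shalf}{{\textstyle \frac{1}{2}}}
\newcommand{\squart}{{\textstyle \frac{1}{4}}}
\newcommand{\sthreeq}{{\textstyle \frac{3}{4}}}
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newcommand{\qed}{\hfill\vrule height0.75em width0.5em depth0.25em}

\section{Introduction}

In this paper we classify closed $G_{2}$-structures on compact $7$-manifolds, up to deformation and one local operation, which we call blowing up. A $G_{2}$-structure on $M$ is a $3$-form $\phi$ which is positive at every point (the definition is in Section 2), and it is closed if $d\phi=0$. The closed structures form the domain of Hitchin's volume functional, whose critical points are the torsion-free structures, and they are the setting for Donaldson's boundary value problem \cite{D1},\cite{D2}. The local theory of the critical points is well developed, but the global structure of the domain is poorly understood. The background is as follows.
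\begin{enumerate}
\item On an open manifold, closed $G_{2}$-structures obey Gromov's $h$-principle \cite{EM}, so their classification is a matter of homotopy theory.
\item On compact manifolds the same is true of {\it coclosed} $G_{2}$-structures, by work of Crowley and Nordstr\"om \cite{CN1}, and of many other kinds of closed stable form, by work of Mayther \cite{Ma}.
\item These methods do not apply to closed $G_{2}$-structures on compact manifolds. If we write $\phi=dt\wedge\omega+\rho$ and fix $\rho$, the admissible $\omega$ form a proper convex cone, which rules out convex integration. In this respect the subject resembles symplectic topology, as is remarked in \cite{CN1}.
\end{enumerate}

Our blow-up changes a closed $G_{2}$-structure inside an arbitrarily small ball, by inserting a fixed model. Its topological effect is the connected sum with a fixed $2$-connected manifold $Q$ having $H^{3}(Q;\bZ)=H^{4}(Q;\bZ)=\bZ^{2}$. We say that two closed $G_{2}$-structures are {\it birationally equivalent} if they are joined by a finite sequence of diffeomorphisms, deformations through closed $G_{2}$-structures, blow-ups and blow-downs. The main results are these.
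\begin{itemize}
\item Closed $G_{2}$-structures which are homotopic through arbitrary $G_{2}$-structures are birationally equivalent. Hence birational equivalence is a purely topological relation (Theorem 1). This holds on every compact $7$-manifold, with or without boundary.
\item For $2$-connected manifolds with torsion-free cohomology the invariant $\nu\in\bZ/48$ of \cite{CN1} is a complete birational invariant, and there are exactly $48$ classes (Theorem 2).
\item If conifold transitions along circles are also allowed, then $\nu$ is a complete invariant for all simply connected manifolds with torsion-free $H^{4}$ (Theorem 3).
\end{itemize}
The last two statements give a version, for closed $G_{2}$-structures, of Reid's conjectural connected web of Calabi-Yau 3-folds \cite{R}. Analogous transitions between $G_{2}$-manifolds are discussed in \cite{CHNP},\cite{HM}. For example it follows that all simply connected twisted connected sums with torsion-free $H^{4}$ lie in a single web.

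We should say what is not achieved. We have no bound on the number of blow-ups, and the intermediate structures are closed but not torsion-free. We have not been able to dispense with blow-ups, and in particular we do not decide whether $S^{7}$ has a closed $G_{2}$-structure. Section 5 isolates the one local problem which stands in the way.

The proof has two parts. In Section 3 we show that the blown-up ball carries a family of closed $G_{2}$-structures along which a certain \lq\lq mass'' becomes as negative as we wish. In Section 4 we use arrays of such balls to escape from the convex cone in (3) above. The plan of reducing an $h$-principle to standard defects comes from wrinkling theory and from Borman, Eliashberg and Murphy \cite{BEM}, and the dense superposition of one local model is in the spirit of Lohkamp's work on negative Ricci curvature \cite{Lo}. The model itself is suggested by the Bryant-Salamon geometry of $\Lambda^{2}_{+}S^{4}$ \cite{BS},\cite{AW} and the flop of the conifold.

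\section{Review of the algebra, and a symmetric ansatz}

Write $\bR^{7}={\rm Im}\,\bH\oplus\bH$, with co-ordinates $(x,y)$, and put $r=|x|$, $R=|y|$. For $(abc)$ a cyclic permutation of $(123)$ let $\omega_{a}=dy_{0}dy_{a}+dy_{b}dy_{c}$, and set
$$ \Theta=\sum x_{a}\omega_{a},\qquad \phi_{0}=d\Theta-dx_{123}, $$
where $dx_{123}=dx_{1}dx_{2}dx_{3}$. We call a $3$-form {\it positive} if it is linearly equivalent to $\phi_{0}$. This is an open condition. A positive form determines an orientation, so we do not fix one in advance. We use the following standard facts.
\begin{itemize}
\item The positive forms inducing a given orientation make up $GL^{+}(7,\bR)/G_{2}$, which is homotopy equivalent to $\bR{\bf P}^{7}$. The group $G_{2}$ is connected and acts transitively on unit covectors.
\item With $t=x_{1}$, $z_{1}=x_{2}-ix_{3}$, $z_{2}=y_{0}+iy_{1}$, $z_{3}=y_{2}+iy_{3}$ we have
\begin{equation}\label{cx} \phi_{0}=dt\wedge(\kappa_{1}+\kappa_{2}+\kappa_{3})+{\rm Re}(dz_{1}dz_{2}dz_{3}),\qquad \kappa_{a}={\textstyle\frac{i}{2}}dz_{a}d\overline{z}_{a}. \end{equation}
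Note that $dt\wedge\kappa_{1}=-dx_{123}$.
\item The form $d\Theta-\lambda\,dx_{123}$ is positive if and only if $\lambda>0$. More generally, consider $\phi=\sum dx_{a}\wedge\Omega_{a}-\lambda\,dx_{123}$, where the $\Omega_{a}$ are any $2$-forms on $\bR^{4}$. If $\phi$ is positive then the matrix $(\Omega_{a}\wedge\Omega_{b})$ is definite, as one sees by computing $(i_{w}\phi)^{2}\wedge\phi$ for $w\in\bR^{3}$. If this matrix is definite then a linear change of $x$ and of $y$ makes $\Omega_{a}=\omega_{a}$, so $\phi$ is positive for exactly one sign of $\lambda$. (Compare \cite{Ba}.)
\end{itemize}

Let $Y$ be the quotient of $Sp(1)\times Sp(1)$ by the diagonal circle $\{e^{i\theta}\}$. We identify $Y$ with $S^{2}\times S^{3}\subset\bR^{7}$ by $[p,q]\mapsto(pi\overline{p},p\overline{q})$. The invariant forms on $Y$ are well known (see \cite{FH}, for example). Define $e_{a},f_{a}$ by
$$ \overline{p}\,dp=-\shalf(e_{1}i+e_{2}j+e_{3}k),\qquad \overline{q}\,dq=-\shalf(f_{1}i+f_{2}j+f_{3}k), $$
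so that $de_{1}=e_{2}e_{3}$, and so on. The forms
$$ \alpha=f_{1}-e_{1},\quad \eta_{\pm}=f_{2}f_{3}\mp e_{2}e_{3},\quad \eta_{1}=e_{3}f_{2}-e_{2}f_{3},\quad \eta_{2}=e_{2}f_{2}+e_{3}f_{3} $$
descend to $Y$ and satisfy $d\alpha=\eta_{+}$, $d\eta_{-}=0$, $d\eta_{1}=-\alpha\wedge\eta_{2}$. The four $2$-forms are orthogonal for the wedge product, and $\eta_{1}^{2}=\eta_{2}^{2}=\eta_{+}^{2}=-\eta_{-}^{2}\neq0$.

Given functions $P>0$ and $T$, and a $1$-form $\mu$, on a surface, we get a closed $3$-form on the product of the surface with $Y$:
\begin{eqnarray*} \Psi(P,T,\mu)&=&d(P\eta_{1}+T\eta_{-}+\mu\wedge\alpha)\\ &=&dP\wedge\eta_{1}-P\alpha\wedge\eta_{2}-\mu\wedge\eta_{+}+dT\wedge\eta_{-}+d\mu\wedge\alpha. \end{eqnarray*}
This does not change when a constant is added to $T$.

\begin{lem}
The form $\Psi(P,T,\mu)$ is positive if and only if the quadratic form $dP^{2}+\mu^{2}-dT^{2}$ is positive definite and $d\mu$ is a positive multiple of $dP\wedge\mu$.
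\end{lem}

Before the proof we describe the basic examples. Putting $x=r\,pi\overline{p}$ and $y=R\,p\overline{q}$ we have
$$ \overline{p}\,dx\,p=dr\,i-re_{3}\,j+re_{2}\,k,\qquad \overline{p}\,dy\,q=dR+R(\overline{p}\,dp-\overline{q}\,dq). $$
So $\varpi=e_{2}e_{3}=\shalf(\eta_{-}-d\alpha)$ is the solid angle form on $\bR^{3}\setminus\{0\}$, and
$$ \Theta=P(d\xi\wedge\alpha+\eta_{1}+\eta_{-}),\qquad {\rm where}\ \ P=\squart rR^{2},\ \ \xi=\log R^{2}. $$
For a function $m(r,R)$, which we think of as a mass, define
\begin{equation}\label{mass} \phi[m]=d(\Theta-2m\varpi)=\Psi(P,\ P-m,\ P\,d\xi-dm). \end{equation}
Thus $\phi_{0}=\phi[r^{3}/6]$. For these data $d\mu=\shalf R\,dr\,dR$ and
\begin{eqnarray} dP^{2}+\mu^{2}-dT^{2}&=&\squart R^{2}\,(r^{2}dR^{2}+2m_{R}\,dR\,dr+2m_{r}\,dr^{2}),\label{q1}\\ dP\wedge\mu&=&{\textstyle\frac{1}{8}}R\,(rR^{2}-2Rm_{R}+4rm_{r})\,dr\wedge dR.\label{q2} \end{eqnarray}

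\begin{proof}[Proof of Lemma 1]
The form $\Psi$ is of the type in the third item above, with $\bR^{3}$ corresponding to the surface and the direction dual to $\alpha$. The matrix $(\Omega_{a}\wedge\Omega_{b})$ is a non-zero multiple of $dP^{2}+P^{2}\alpha^{2}+\mu^{2}-dT^{2}$, which gives the first condition. When that holds, $dP$ and $\mu$ are a basis of covectors and $dT$ lies in the corresponding open unit disc. The set of such pointwise data is connected, so the admissible sign of $d\mu/(dP\wedge\mu)$ is universal. By (\ref{q2}) it is positive for $\phi_{0}$. \qed
\end{proof}

It follows from (\ref{q1}),(\ref{q2}) that, where $r,R>0$, the form $\phi[m]$ is positive if and only if
\begin{equation}\label{ineq} m_{R}^{2}<2r^{2}m_{r}. \end{equation}
This condition is convex in $m$. If $m=r^{3}f(r^{2},R^{2})$ with $f$ smooth then $\phi[m]$ is smooth on $\bR^{7}$. Along $\{x=0\}$ it equals $d\Theta-6f\,dx_{123}$ and along $\{y=0\}$ it equals $d\Theta-2r^{-2}m_{r}\,dx_{123}$. So it is positive on these two sets when $f>0$ and $m_{r}>0$ respectively.

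Finally, the involutions
$$ \iota_{1}[p,q]=[q,p],\qquad \iota_{2}[p,q]=[pj,qk] $$
of $Y$ pull $\Psi(P,T,\mu)$ back to $\Psi(P,T,-\mu)$ and $\Psi(P,-T,-\mu)$ respectively.

\section{The blow-up--local theory}

Everything in the paper rests on the construction in this section. We fix $N=13^{4}$; the reason for this number will appear in 4.1, and any other constant could be treated in the same way.

\begin{prop}
There is a number $r_{1}$ and a smooth family of closed forms $\sigma_{v}=\phi[m_{v}]$ on $\bR^{7}$, for $0\leq v\leq N$, with the following properties. Let $D=\{r\leq r_{1},R\leq5\}$.
\begin{enumerate}
\item The form $\sigma_{0}$ is positive everywhere, and each $\sigma_{v}$ is positive outside the interior of $D$.
\item The function $m_{v}$ is independent of $R$ for $R\geq4$. As $\epsilon\rightarrow0$ the functions $m_{v}(x/\epsilon,y)$ converge in $C^{1}$, uniformly in $v$ and on compact subsets of $\{x\neq0\}$, to functions $m_{v}^{\infty}(y)$. We have $m_{v}^{\infty}\leq\shalf$ everywhere and $m_{v}^{\infty}\leq\shalf-v$ for $|y|\leq1$.
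\item There is a compact manifold $\tilde{D}$, identified with $D$ near the boundary, and a smooth family of closed positive forms $\Phi_{v}$ on $\tilde{D}$, with $\Phi_{v}=\sigma_{v}$ near the boundary.
\item The manifold $\tilde{D}$ has the homotopy type of a chain of embedded spheres $S^{4},S^{3},S^{4},S^{3}$, each meeting the next transversally in one point. The class $p_{1}(\tilde{D})$ takes the value $\pm4$ on the $4$-spheres.
\end{enumerate}
\end{prop}

The proof is in three steps. First fix a non-decreasing smooth function $\theta_{1}(P)$, equal to $0$ for $P\leq1$ and to $1$ for large $P$, with $\theta_{1}'\leq1/(N+1)$. Then fix $h\in(0,1]$ so small that
\begin{equation}\label{hsmall} 48h\,\theta_{1}'(P)\leq P^{-3/2}. \end{equation}
All later choices are made smoothly in $v$, with constants independent of $v$.

\

{\bf Step 1: a chain of four corners.} For $l>0$ choose a function $m=r^{3}f(r^{2},R^{2})$, depending smoothly on $l$, such that $f>0$, such that $m_{r}>0$ on $\{R=0,\ 0<r\leq1\}$, and such that
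$$ m=l+P+\log r\ \ \ {\rm near}\ (r,R)=(1,0),\qquad\quad m=P^{3}\ \ \ {\rm for}\ R\geq1. $$
Then $\phi[m]$ is positive on $\{r\leq1,P\leq\delta\}$ for small $\delta$. For $R\leq1$ this is because it is positive where $P=0$, and for $R\geq1$ it follows from (\ref{ineq}). The form has two local symmetries.

Near the sphere $\{r=1,y=0\}$ we have $T=-l-\log r$ and $\mu=-(1+P)\,dr/r$. The map $\tau_{2}(x,y)=(x^{-1},-xy)$ preserves $P$, inverts $r$ and acts on $Y$ by $\iota_{2}$. So it preserves $\phi[m]$ near this sphere, and it interchanges the two sides of $\{r=1\}$.

For $R\geq1$ we have
\begin{equation}\label{edge} T=P-P^{3},\qquad \mu=P\,d\zeta, \end{equation}
where $\zeta=\xi-\frac{3}{2}P^{2}$. Using the smooth co-ordinates $X=\squart R^{2}x$, $g=y/R$ and $\zeta$, we regard (\ref{edge}) as a structure on a neighbourhood of $\{X=0\}$ in $E=\bR^{3}\times S^{3}\times\bR$, with $P=|X|$. It is preserved by translations of $\zeta$, by $g\mapsto-g$ and by $\tau_{1}(X,g,\zeta)=(\overline{g}Xg,\overline{g},2-\zeta)$. The last map acts on $Y$ by $\iota_{1}$ and interchanges the two sides of $\{\zeta=1\}$.

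Let $C_{1},C_{4}$ be copies of $\{r\leq1,P\leq\delta\}$ and let $C_{2},C_{3}$ be copies of the part of this set where $\zeta\leq1$. Use the parameter $l=h+v/2$ on $C_{1},C_{2}$ and $l=h$ on $C_{3},C_{4}$. Glue $C_{1}$ to $C_{2}$ by $\tau_{2}$, $C_{2}$ to $C_{3}$ by $\tau_{1}$, and $C_{3}$ to $C_{4}$ by $\tau_{2}$. We obtain a smooth manifold $C$ with a closed positive form.

The set $\{P>0\}$ in $C$ is the product of $Y$ with a strip; we use the product structure which continues that of $C_{4}$. The form is then $\Psi(P,T,\mu)$ for global data on the strip. If $T_{i}$ denotes the function $P-m$ of the piece $C_{i}$, we can take $T$ to be
$$ T_{1}+v,\qquad -T_{2}-2h,\qquad -T_{3}-2h,\qquad T_{4} $$
on the four pieces. In particular $-2h\leq T\leq v$ where $P=0$. The unbounded end of $C_{4}$ is the end $\zeta\rightarrow+\infty$ of the model (\ref{edge}). Since $\iota_{2}\iota_{1}\iota_{2}$ is the composite of $\iota_{1}$ with $g\mapsto-g$, the unbounded end of $C_{1}$ is the end $\zeta\rightarrow-\infty$ of the same model, {\it but with $T$ increased by $v$}. This shift is the point of the construction.

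By Lemma 1, $\mu$ does not vanish on the line $\{P=\delta\}$. After translating the two ends we can extend $\zeta$ to a co-ordinate on this line, so that the ends contain $\{\zeta\leq\shalf\}$ and $\{\zeta\geq\sthreeq\}$ respectively. On the line write
$$ \mu=a_{0}(\zeta)\,d\zeta,\qquad T=\delta-\delta^{3}+F_{0}(\zeta). $$
Then $|F_{0}'|<a_{0}$, again by Lemma 1. We have $F_{0}=v$ for $\zeta\leq\shalf$ and $F_{0}=0$ for $\zeta\geq\sthreeq$, with $a_{0}=\delta$ in both ranges. We take $\delta$ so small that $-3h\leq F_{0}\leq v+h$. Extend $\zeta$ to a neighbourhood of the line so that it is constant along the kernel of $\mu$. Then $(P,\zeta)$ are co-ordinates there, and $\mu$ is a multiple of $d\zeta$.

\

{\bf Step 2: extension to large $P$.} We extend the data over the half-plane $\{P\geq\delta\}$, with $\mu=a(P,\zeta)\,d\zeta$. The conditions of Lemma 1 hold if
\begin{equation}\label{cond} a>0,\qquad a_{P}>0,\qquad T_{P}^{2}+a^{-2}T_{\zeta}^{2}<1. \end{equation}
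Let $n(P)$ be the continuous function with
$$ n=P^{3}\ \ {\rm on}\ [0,\delta],\qquad n'=1\ \ {\rm on}\ (\delta,2\delta),\qquad n'={\textstyle\frac{1}{8}}\min(P,P^{-3/2})\ \ {\rm on}\ (2\delta,\infty). $$
Let $\chi(\zeta)$ be a cut-off function, equal to $1$ for $\zeta\leq\squart$ and to $0$ for $\zeta\geq\shalf$. Define
$$ T=P-n(P)+F_{0}+\theta_{1}(P)\,(v\chi-F_{0}). $$
We have $-(N+1)\leq v\chi-F_{0}\leq3h$. So for $P>2\delta$, using (\ref{hsmall}), we get $\shalf n'\leq1-T_{P}\leq\frac{9}{8}$ and hence
\begin{equation}\label{room} 1-T_{P}^{2}\geq\squart n'. \end{equation}
The derivative $T_{\zeta}$ is bounded, by $K$ say, and vanishes unless $\squart\leq\zeta\leq\sthreeq$.

Let $\chi_{1}(\zeta)\geq0$ be supported in $(0,1)$ and equal to $1$ on $[\squart,\sthreeq]$, and let $\theta_{2}(P)$ increase from $0$ to $1$ over $[\delta,2\delta]$. For a constant $A>0$ put
$$ a=P+(1-\theta_{3})(a_{0}-\delta+A\theta_{2}\chi_{1})+\theta_{3}\,v\chi', $$
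where $\theta_{3}(P)$ vanishes for $P\leq2\delta$, is equal to $1$ for large $P$, and varies so slowly that $a_{P}\geq\shalf$. For $\delta<P<2\delta$ we have $T_{P}=0$ and $|T_{\zeta}|<a_{0}\leq a$, so (\ref{cond}) holds. For $P>2\delta$ and $\squart\leq\zeta\leq\sthreeq$ we have $a\geq A+P/2$. If $A$ is large then $(A+P/2)^{2}n'(P)>4K^{2}$ for all $P\geq 2\delta$, and (\ref{cond}) follows from (\ref{room}).

The functions $a,T$ are continuous across $P=\delta$ and are smooth apart from corners along $P=\delta,2\delta,1$, where (\ref{cond}) holds on each side. Only $a_{P}$ and $T_{P}$ jump, and (\ref{cond}) is open and convex in these variables. So we can remove the corners by mollifying in the variable $P$ near the three lines, with a symmetric kernel. We apply the same smoothing to $n$, keeping the name; then $0<n'<2$. Put $k(P)=\int_{0}^{P}n'(s)\,ds/s$. For small $\delta$,
$$ n(\infty)<\shalf,\qquad k(\infty)<1, $$
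since these numbers are close to $\frac{5}{16}$ and $\log2+\frac{5}{24}$.

We now have a closed positive form on a manifold which is obtained from $E$ by replacing a compact set $E_{0}=\{0\leq\zeta\leq1,\ P\leq P_{1}\}$, for some large $P_{1}$. Outside $E_{0}$, and near its boundary, the data are
$$ T=P-n(P)+v\chi,\qquad \mu=P\,d\zeta+v\,d\chi. $$

\

{\bf Step 3: insertion in $\bR^{7}$.} Identify $E$ with $\{y\neq0\}\subset\bR^{7}$ by setting $\xi=\zeta+k(P)$. Then $E_{0}$ lies in $\{1\leq R<3\}$ and, by (\ref{mass}), the form outside $E_{0}$ is $\phi[n(P)-v\chi(\zeta)]$. The function $\chi(\zeta)$ is $1$ for $R\leq1$ and $0$ for $R\geq3$, and it makes no contribution to the form where it is locally constant.

Choose a function $\varrho(R)>0$ with $0\leq\varrho'\leq1$ which is equal to $R$ on $[\shalf,3]$ and is constant near $0$ and for $R\geq4$. Put $w=\varrho^{2}/4$, so that $(w')^{2}\leq w$, and $rw=P$ near $E_{0}$. For the function $n(rw)$ the inequality (\ref{ineq}) reads $n'(w')^{2}<2w$, which is true. So $\phi[n(rw)]$ is smooth and positive on all of $\bR^{7}$. Now replace $E_{0}\subset\bR^{7}$ as in Step 2 and use the form $\phi[n(rw)-v\chi]$ on the complement. This gives a manifold $W$ with a closed positive form $\Phi_{v}$. As $v$ varies we have a smooth family of manifolds which is constant outside a compact set, so we may regard $W$ as fixed.

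Define
$$ m_{v}=n(rw)-v\,\theta_{4}(r)\chi(\zeta), $$
where $\theta_{4}$ vanishes near $0$ and equals $1$ for $r\geq1$. Take $r_{1}=4P_{1}+2$, and let $\tilde{D}$ be the part of $W$ bounded by $\partial D$. Items (1) and (3) are then clear. Item (2) holds with $m_{v}^{\infty}=n(\infty)-v\chi(\xi-k(\infty))$, because $n(\infty)-n$ and $k(\infty)-k$ are multiples of negative powers of $P$ when $P$ is large.

For item (4), note that $W$ is obtained from the product of $Y$ with a closed half-plane by collapsing the fibres over the boundary line, where $P=0$. Hence it retracts onto $\{P=0\}$. This set is a chain $\bR^{3},S^{4},S^{3},S^{4},S^{3},\bR^{4}$, whose five junctions are the origin and the corners of $C_{1},\dots,C_{4}$. The form $\Phi_{v}$ vanishes on the $4$-spheres. So they are coassociative and have normal bundle $\Lambda^{2}_{+}S^{4}$, which has $p_{1}=4$. This completes the proof of Proposition 1. \qed

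\

Let $\phi$ be a $G_{2}$-structure on $M$. A {\it standard ball} is an embedding $j$ of $D$ in the interior of $M$ with $j^{*}\phi=c\sigma_{0}$, for a constant $c>0$. The {\it blow-up} along $j$ is obtained by replacing $j(D)$ with $(\tilde{D},c\Phi_{0})$. It is closed if $\phi$ is, and the new manifold is $M\sharp Q$, where $Q=W\cup\{\infty\}$. The inverse operation is a {\it blow-down}. This completes the definition of birational equivalence given in the Introduction. If $M$ has a boundary, all the operations are required to be trivial near it.

\begin{lem}
\begin{enumerate}
\item Any closed $G_{2}$-structure can be deformed, by exact forms supported in an arbitrarily small ball, to one which contains a standard ball.
\item If $M$ is connected then, up to homotopy and diffeomorphism, a blow-up of a $G_{2}$-structure $\phi$ depends only on the homotopy class of $\phi$.
\end{enumerate}
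\end{lem}
\begin{proof}
In local co-ordinates $\phi$ is the sum of a constant form and $d\beta$, where $\beta$ vanishes to second order at the origin. Cutting off $\beta$ makes $\phi$ constant near the origin. By scaling, it is then enough to find a compactly supported deformation of $\phi_{0}$ on $\bR^{7}$.

Let $\theta(r)$ increase from $0$ to $1$ over $[r_{1}+1,r_{1}+2]$. Let $\hat{m}(r)$ vanish for $r\leq r_{1}$, have positive derivative for $r>r_{1}$ and equal $r^{3}/6$ for large $r$. If $\hat{m}$ is steep enough on $[r_{1}+1,r_{1}+2]$ then $m'=(1-\theta)m_{0}+\hat{m}$ satisfies (\ref{ineq}). For $R\geq4$ the function $m'$ depends only on $r$, so we can interpolate very slowly in $R$, starting beyond $R=5$, from $m'$ to $r^{3}/6$. We get a positive form $\phi[m'']$ with $m''=m_{0}$ on $D$ and $m''=r^{3}/6$ outside a compact set. By convexity the linear path from $r^{3}/6$ to $m''$ gives the deformation.

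For the second item, we can assume after an isotopy and a scaling that the two standard balls coincide. A homotopy between the two structures restricts to a loop of $G_{2}$-structures on $D$. Since $\pi_{1}GL^{+}(7,\bR)\rightarrow\pi_{1}(GL^{+}(7,\bR)/G_{2})$ is onto, we can make this loop contractible by composing with an isotopy which rotates the ball. The homotopy can then be made constant on $D$, and so passes to the blow-ups. \qed
\end{proof}

\section{The global problem}
\subsection{A periodic model}

Let $D^{+}=\{r\leq2r_{1},R\leq6\}$. The next Proposition says that a multiple of $dt$, however large, can be added to a positive form, at the price of introducing copies of the forms $\sigma_{v}$.

\begin{prop}
Let $\phi_{*}$ be a constant positive $3$-form and $\gamma$ a constant $2$-form on $\bR\times\bR^{6}$, with first co-ordinate $t$. Let $b(t)\geq0$ be a smooth function of compact support in a bounded open interval $I$. Then there are a lattice $\Lambda\subset\bR^{6}$, finitely many affine embeddings $j_{l}:D^{+}\rightarrow I\times\bR^{6}/\Lambda$ with disjoint images, numbers $u_{l}\in(0,1)$, and a smooth family of $2$-forms $\beta_{u}$, $0\leq u\leq1$, supported in a compact subset of $I\times\bR^{6}/\Lambda$ and with $\beta_{0}=0$, such that the closed forms
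$$ \psi_{u}=\phi_{*}+u\,b(t)\,dt\wedge\gamma+d\beta_{u} $$
have the following properties.
\begin{enumerate}
\item For $u\geq u_{l}$ we have $j_{l}^{*}\psi_{u}=c_{l}\sigma_{v_{l}(u)}$ on $D$, where $c_{l}>0$ and $v_{l}$ is a smooth function with values in $[0,N]$ which vanishes near $u_{l}$.
\item The form $\psi_{u}$ is positive outside the interiors of those $j_{l}(D)$ for which $u>u_{l}$.
\end{enumerate}
\end{prop}

\begin{proof}
After a linear change of co-ordinates, which rescales $t$, we can suppose that $\phi_{*}$ is given by (\ref{cx}). Put $\kappa=\kappa_{1}+\kappa_{2}+\kappa_{3}$. Choose disjoint subintervals $I_{0},\dots,I_{3}$ of $I$ and functions $b_{a}\geq0$, supported in $I_{a}$, with the same integral as $b$. For any constant $K$ the form $b\,dt\wedge\gamma$ differs by the derivative of a compactly supported form from
$$ b_{0}\,dt\wedge(\gamma+K\kappa)-\sum_{a=1}^{3}Kb_{a}\,dt\wedge\kappa_{a}. $$
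If $K$ is large then adding a non-negative multiple of the first term to $\phi_{0}$ preserves positivity, since it replaces $\kappa$ by a positive multiple of a form close to $\kappa$. The other terms have disjoint supports, and the $\kappa_{a}$ are interchanged by cyclic permutations of the $z_{a}$. So it is enough to treat the family
$$ d\Theta-(1-ub(x_{1}))\,dx_{123}, $$
provided that we can take $\Lambda=13L\bZ^{6}$ for every large integer $L$.

Let $B=I\times\bR^{2}/\bZ^{2}$, with co-ordinates $x$ and volume $V$, and put $c=V/(16\pi N)$. Choose a positive integer $q\geq4V^{-1}\int b$ and $qN$ disjoint closed balls $B_{k}\subset B$, with centres $x^{k}$ and radius $3\varrho$. Choose $y^{k}\in\bZ^{4}$ so that each of the $q$ successive blocks of $N$ indices runs through all the classes in $\bZ^{4}/13\bZ^{4}$. By item (2) of Proposition 1 there is a function $m_{v}^{k}(x,y)$ which is equal to $m_{v}(x,y-y')$ when $|y-y'|\leq6$, for $y'\in y^{k}+13\bZ^{4}$, and is independent of $y$ elsewhere. Define $m_{v}^{k,\infty}(y)$ in the same way. The closed unit balls about the points of $\bZ^{4}$ cover $\bR^{4}$, so summing over any one block,
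\begin{equation}\label{block} \sum_{k}m_{N}^{k,\infty}(y)\leq\shalf N-N=-\shalf N\qquad{\rm for\ all}\ y. \end{equation}

Next we fix some forms on $B$, calling a $3$-form non-negative if it is a non-negative multiple of $dx_{123}$.
\begin{itemize}
\item A $3$-form $\lambda_{*}\geq0$ of integral $1$, with compact support disjoint from the balls.
\item For each $k$, a $2$-form $\varpi_{k}$ on $B\setminus\{x^{k}\}$ with $d\varpi_{k}=-4\pi\lambda_{*}$, which is the solid angle form about $x^{k}$ on $B_{k}$ and vanishes on the other balls and near the ends of $B$. This exists because the complement of the balls is connected and the solid angle form has integral $4\pi$.
\item Non-negative $3$-forms $\lambda',\lambda'_{k}$, rotationally symmetric on the balls, the sum of whose integrals is less than $V/4$. The form $\lambda'$ is $dx_{123}$ near the ends of $B$ and vanishes precisely on the balls $|x-x^{k}|\leq\varrho$. The form $\lambda'_{k}$ is supported in $B_{k}$ and has no zeros in $|x-x^{k}|\leq\varrho$.
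\end{itemize}

Take $u_{*}\in(0,1)$ with $u_{*}\int b<V/4$. We use smooth non-decreasing functions $s_{0},s_{1},v_{1},s_{2},v_{2},\dots,s_{qN},v_{qN}$ of $u$. Each starts at $0$; the $s_{k}$ rise to $1$ and the $v_{k}$ to $N$. They do so one at a time, in the order listed, on disjoint closed subintervals of $[0,u_{*}]$, and $s_{0}\geq u/u_{*}$ on $[0,u_{*}]$. Put
$$ \lambda_{u}=(1-s_{0})\,dx_{123}+s_{0}\Big(\lambda'+\sum_{k\geq1}(1-s_{k})\lambda'_{k}\Big),\qquad A_{u}=V-u\int b-\int_{B}\lambda_{u}. $$
Let $\epsilon=c/L^{2}$, and let $\vartheta_{k}(x)$ be a cut-off function supported in $B_{k}$ and equal to $1$ for $|x-x^{k}|\leq2\varrho$. Define
$$ M_{k}(x,y)=\vartheta_{k}\,m^{k}_{v_{k}}\Big(\frac{x-x^{k}}{\epsilon},\frac{y}{L}\Big)+(1-\vartheta_{k})\,m_{v_{k}}^{k,\infty}\Big(\frac{y}{L}\Big), $$
$$ \psi_{u}=d\Theta-\lambda_{u}-A_{u}\lambda_{*}-2c\sum_{k\geq1}s_{k}\,d(M_{k}\varpi_{k}). $$
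The forms $M_{k}\varpi_{k}$ are smooth and periodic, and $\lambda_{u}+A_{u}\lambda_{*}-(1-ub)dx_{123}$ has compact support and integral zero on $B$. So $\psi_{u}$ has the required shape, with $\beta_{0}=0$.

Consider first the region where $|x-x^{k}|\geq2\varrho$ for all $k$. As $L\rightarrow\infty$ the difference between $\psi_{u}$ and
$$ d\Theta-\lambda_{u}-\Big(A_{u}-\frac{V}{2N}\sum_{k\geq1}s_{k}\,m_{v_{k}}^{k,\infty}(y/L)\Big)\lambda_{*} $$
tends uniformly to zero. The density of $\lambda_{u}$ has a positive lower bound in this region, so $\psi_{u}$ is positive there for large $L$ if the bracket is non-negative. While $s_{0}$ is rising the sum vanishes and $A_{u}\geq\sthreeq s_{0}V-u\int b\geq0$. From then until $u=u_{*}$ we have $A_{u}\geq V/2$. By (\ref{block}) each completed block adds at least $V/4$ to the bracket, and the one incomplete block subtracts at most $V/4$. Finally, for $u\geq u_{*}$ the bracket is at least $\sthreeq V-\int b+qV/4>0$.

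In the region $|x-x^{k}|\leq2\varrho$, taking $x^{k}$ as origin,
$$ \psi_{u}=\phi\big[\hat{m}(r)+c\,s_{k}\,m^{k}_{v_{k}}(x/\epsilon,y/L)\big], $$
where $\hat{m}$ is the non-decreasing function with $\hat{m}(0)=0$ and $2d(\hat{m}\varpi)=\lambda_{u}$. If $s_{k}=0$ this form is positive, because $\lambda_{u}$ has no zeros on $B_{k}$. Since $c=\epsilon L^{2}$, the inequality (\ref{ineq}) is invariant under the rescaling $m\mapsto c\,m(x/\epsilon,y/L)$. It is also preserved by multiplying $m$ by a number in $(0,1]$ and by adding $\hat{m}$, and so are the positivity conditions on the axes. Thus, for $s_{k}>0$, the form $\psi_{u}$ is positive wherever the corresponding copy of $\sigma_{v_{k}}$ is. When $s_{k}=1$ the function $\hat{m}$ vanishes for $r\leq\varrho$, so for large $L$ the maps
$$ (x,y)\mapsto(x^{k}+\epsilon x,\ L(y'+y)),\qquad y'\in y^{k}+13\bZ^{4}, $$
pull $\psi_{u}$ back to $c\sigma_{v_{k}}$ on $D^{+}$. Their lifts to $I\times\bR^{6}/\Lambda$ are the embeddings $j_{l}$. For $u_{l}$ we take a time after $s_{k}$ has reached $1$ and before $v_{k}$ starts to rise. \qed
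\end{proof}

\subsection{Reduction to standard defects}

Let $M$ be a compact $7$-manifold, let $\Xi$ be a point or the interval $[0,1]$, and put $Z=M\times\Xi$. We consider forms on $M$ depending smoothly on $s\in\Xi$, and $d$ always denotes the derivative along $M$.

A {\it defect} of a family of $3$-forms $\phi^{s}$ consists of a compact set $J\subset\Xi$, a constant $c>0$ and smooth families, defined for $s$ near $J$, of embeddings $j^{s}:D\rightarrow{\rm int}\,M$ and of numbers $v(s)\in[0,N]$. We require that
$$ (j^{s})^{*}\phi^{s}=c\,\sigma_{v(s)}\qquad{\rm for}\ s\in J, $$
and that $v$ vanishes near the frontier of $J$ in $\Xi$. We use the same word for the compact subset of $Z$ swept out by the $j^{s}(D)$, $s\in J$. The family is {\it nearly positive} if it is positive outside a finite number of disjoint defects.

The {\it resolution} of a nearly positive form is the $G_{2}$-structure obtained by replacing each defect with $(\tilde{D},c\Phi_{v})$. It is closed if the original form is. Suppose that $\Xi=[0,1]$. Since $\sigma_{0}$ is positive, we can shrink each set $J$ to a finite union of intervals. Between the end points of these intervals the resolutions vary smoothly, on a manifold which can be taken to be fixed. At an interior end point $v=0$, so the defect is a standard ball and the resolution changes by a blow-up or a blow-down. Thus {\it the resolutions of a nearly positive family of closed forms are all birationally equivalent}.

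\begin{prop}
Let $\phi$ be a family of closed $3$-forms and $\phi_{+}$ a family of positive $3$-forms, which agree near a closed set $A\subset Z$ containing $\partial Z$. Then there is a family of $2$-forms $\beta$, vanishing near $A$, such that $\phi+d\beta$ is nearly positive, with defects disjoint from $A$. When $\Xi$ is a point, the resolution of $\phi+d\beta$ is obtained from $\phi_{+}$ by homotopies and blow-ups which are trivial near $A$.
\end{prop}

\begin{proof}
Using the co-ordinate functions $t_{a}$ of an embedding of $M$ in Euclidean space we can write
\begin{equation}\label{dec} \phi=\phi_{+}+\sum_{a=1}^{p}dt_{a}\wedge\gamma_{a}, \end{equation}
with $2$-forms $\gamma_{a}$ vanishing near $A$. We remove the terms of the sum one at a time. For the induction we allow the $t_{a}$ to be any smooth functions on $Z$ and $\phi_{+}$ to be nearly positive. We require the $\gamma_{a}$ to be supported in the open set $\Omega\subset Z$ which is the complement of $A$ and of the defects. When $p=0$ there is nothing to prove. Otherwise write $t=t_{p}$ and $\gamma=\gamma_{p}$.

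Multiplying $\gamma$ by a cut-off function which vanishes near $\{dt=0\}$ changes $dt\wedge\gamma$ by an arbitrarily small amount, which we absorb in $\phi_{+}$. So we can assume that $dt\neq0$ on the compact set $S={\rm supp}\,\gamma$.

\

{\it Local models.} Fix disjoint open intervals $I_{0},\dots,I_{8}$ in $(0,1)$ and functions $b_{i}\geq0$ of integral $1$, compactly supported in $I_{i}$. Extend the $b_{i}$ with period $1$ and let $B_{i}$ be a periodic primitive of $b_{i}-1$. Each point $z\in S$ has a neighbourhood $U_{z}\subset\Omega$ with co-ordinates along $M$, depending smoothly on $s$, of which the first is $t$. Let $\phi_{z},\gamma_{z}$ be the values of $\phi_{+},\gamma$ at $z$, regarded as constant forms. For each $i$ apply Proposition 2 to $\phi_{z},\gamma_{z},b_{i},I_{i}$, and extend the result with period $1$ in $t$. This gives periodic forms $\beta^{z,i}_{u},\psi_{u}^{z,i}$ on $\bR^{7}$ and a periodic array of disjoint copies of $D^{+}$, which we call {\it boxes}.

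For each of these models choose a smooth family of maps $\pi_{u}:D^{+}\rightarrow D^{+}$, equal to the identity near the boundary and for $u=0$, such that $\pi_{u}$ sends a neighbourhood of $D$ to the origin when $u\geq\shalf\min u_{l}$. We regard $\pi_{u}$ as acting on each box. The set of points and parameters at which Proposition 2 asserts positivity is compact modulo the periods. So there is an $\eta_{z}>0$ such that, at all of these, the forms $\psi_{u}^{z,i}+e$ and (in a box) $\psi_{u}^{z,i}+\pi_{u}^{*}e$ are positive whenever $\sup|e|<\eta_{z}$. Shrink $U_{z}$ so that on it
\begin{equation}\label{tol} |\phi_{+}-\phi_{z}|+(\max_{i}\sup b_{i})\,|dt\wedge(\gamma-\gamma_{z})|<\shalf\eta_{z}. \end{equation}

Since $\dim Z\leq8$ we can cover $S$ by finitely many open sets $U_{ij}$, $0\leq i\leq8$, each contained in some $U_{z}$, such that sets with the same index $i$ are disjoint. On $U_{ij}$ we use the co-ordinates of this $U_{z}$, and write $\beta^{ij},\psi^{ij}$ for $\beta^{z,i},\psi^{z,i}$. Choose functions $\chi_{ij}$ with values in $[0,1]$, compactly supported in $U_{ij}$, whose sum is $1$ on $S$.

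\

{\it Superposition.} For a form $\omega$ on $\bR^{7}$ write $\omega(\cdot/\epsilon)$ for the form whose coefficients at a point are those of $\omega$ at $\epsilon^{-1}$ times that point. Put
$$ \beta=\epsilon\sum_{i,j}\Big(B_{i}(t/\epsilon)\,\chi_{ij}\gamma+\beta^{ij}_{u}(\cdot/\epsilon)\big|_{u=\chi_{ij}}\Big), $$
\begin{equation}\label{new} \phi'=\phi+d\beta,\qquad \phi'_{+}=\phi_{+}+\sum_{i,j}\chi_{ij}\,dt\wedge\gamma+d\beta. \end{equation}
Then $\phi'=\phi'_{+}+\sum_{a<p}dt_{a}\wedge\gamma_{a}$, and
$$ \phi'_{+}=\phi_{+}+\sum_{i,j}\Big(\chi_{ij}\,b_{i}(t/\epsilon)\,dt\wedge\gamma+(d\beta_{u}^{ij})(\cdot/\epsilon)\big|_{u=\chi_{ij}}\Big)+O(\epsilon), $$
where the error is supported in a fixed compact subset of $\Omega$. The term with indices $i,j$ is supported in the part of $U_{ij}$ where $t/\epsilon\in I_{i}+\bZ$, and {\it these parts are mutually disjoint}. This is why there is no need to match up the lattices of different models. Off these parts $\phi'_{+}=\phi_{+}+O(\epsilon)$. On the part with indices $i,j$ we have, by (\ref{tol}),
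\begin{equation}\label{close} \Big|\phi'_{+}-\psi^{ij}_{u}(\cdot/\epsilon)\big|_{u=\chi_{ij}}\Big|\leq\shalf\eta_{z}+O(\epsilon). \end{equation}
So, for small $\epsilon$, the form $\phi'_{+}$ is positive on $\Omega$ except perhaps in the rescaled boxes.

\

{\it Making the defects standard.} Take a rescaled box belonging to the indices $i,j$, and let $u(s)$ be the value of $\chi_{ij}$ at its centre, extending $\chi_{ij}$ by zero. Then $\chi_{ij}=u(s)+O(\epsilon)$ on the box. If $u(s)=0$ it follows from (\ref{close}) that $\phi'_{+}$ is positive there. For $s$ in the support of $u$ the box lies in $U_{ij}$, once $\epsilon$ is small. Write $\psi$ for the closed form $\psi^{ij}_{u(s)}(\cdot/\epsilon)$ and $\pi$ for the map of the box given by $\pi_{u(s)}$. On the box define
\begin{equation}\label{box} \phi''=\psi+\pi^{*}(\phi'-\psi),\qquad \phi''_{+}=\psi+\pi^{*}(\phi'_{+}-\psi), \end{equation}
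and replace $t_{a},\gamma_{a}$ by $\pi^{*}t_{a},\pi^{*}\gamma_{a}$ for $a<p$. Nothing changes near the boundary of the box, or when $u(s)=0$. So, doing this in all the boxes, we get smooth families on $M$ which satisfy (\ref{dec}) with $p-1$ terms. The homotopy formula for the linear homotopy from the identity to $\pi$ expresses $\phi''-\phi'$ as the derivative of a smooth family of $2$-forms supported in the boxes.

By (\ref{close}) we have $|\phi'_{+}-\psi|<\eta_{z}$ on the box. So $\phi''_{+}$ is positive there, except in the copy of $D$ when $u(s)>u_{l}$. For $s$ near the set $J=\{u(s)\geq u_{l}\}$ the map $\pi$ is constant near this copy of $D$, so there $\phi''_{+}=\psi$ and the new $\gamma_{a}$ vanish. By item (1) of Proposition 2 we have a defect, with $c=\epsilon^{3}c_{l}$ and $v(s)=v_{l}(u(s))$, and it is disjoint from the supports of the $\gamma_{a}$. This completes the inductive step.

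For the last assertion, replace $\chi_{ij}$ by $\tau\chi_{ij}$, for $0\leq\tau\leq1$, in the definition of $\beta$ and in the formulae (\ref{new}),(\ref{box}) for $\phi'_{+},\phi''_{+}$. The estimates are uniform in $\tau$. We get a nearly positive path from $\phi_{+}$ to $\phi''_{+}$, in which the old defects are fixed and each new one appears as a standard ball and then persists. Its resolution is a sequence of homotopies and blow-ups. \qed
\end{proof}

\begin{thm}
Let $\phi^{0},\phi^{1}$ be closed $G_{2}$-structures on a compact $7$-manifold $M$ which are homotopic through $G_{2}$-structures, by a homotopy which is constant near $\partial M$. Then $\phi^{0}$ and $\phi^{1}$ are birationally equivalent.

Consequently, closed $G_{2}$-structures on two compact connected manifolds are birationally equivalent if and only if, after blowing up each of them finitely many times, they are related by a diffeomorphism and a homotopy of $G_{2}$-structures.
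\end{thm}
\begin{proof}
Let $\phi_{+}$ be the homotopy and $\phi$ the linear path from $\phi^{0}$ to $\phi^{1}$, both parametrised so as to be constant near $s=0,1$. Proposition 3, with $A=\partial Z$, gives a nearly positive path of closed forms from $\phi^{0}$ to $\phi^{1}$, having no defects at the ends. This proves the first statement, and hence one direction of the second. The other direction follows from Lemma 2, by induction on the length of the sequence of operations. \qed
\end{proof}

\section{Applications and questions}

In Theorems 2 and 3 all manifolds are compact, connected and without boundary, and homology has integer coefficients. A $G_{2}$-structure $\phi$ on $M$ determines a spin structure and, up to sign, a unit spinor field $s$. If $M$ bounds a compact spin manifold $V$, and an extension of $s$ as a positive spinor field has $n$ zeros, counted with signs, then
$$ \nu(\phi)=\chi(V)-3\,{\rm sign}(V)-2n\ \in\ \bZ/48. $$
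We need the following results.
\begin{enumerate}
\item[(a)] The invariant $\nu$ is preserved by homotopies and diffeomorphisms. On a spin $7$-manifold it takes all $24$ values congruent to $b_{0}+b_{1}+b_{2}+b_{3}$ modulo $2$ (\cite{CN1}, Theorem 1.3).
\item[(b)] The spin characteristic class $p_{1}/2$ of a $7$-manifold is divisible by $2$. Suppose that $M$ is $2$-connected, that $H^{4}(M)$ is torsion-free and that $p_{1}/2$ is twice a primitive class. Then the oriented diffeomorphism type of $M$ is determined by $b_{3}$ (\cite{W},\cite{CN2}). Two $G_{2}$-structures on such an $M$ with the same orientation and the same $\nu$ are related by a diffeomorphism and a homotopy (\cite{CN1}, Corollary 1.13).
\item[(c)] For any metric $g$ on $M$,
$$ \nu(\phi)=2\int_{M}s^{*}\psi_{g}-24(\eta+h)({\cal D})+3\eta({\cal B})\quad{\rm mod}\ 48 $$
(\cite{CGN}, Theorem 1.2). Here $\psi_{g}$ is the Mathai-Quillen form of the spinor bundle, ${\cal D}$ and ${\cal B}$ are the Dirac and odd signature operators, and $h$ is the dimension of the kernel. The integrand is a local, natural density which changes sign when $\phi$ is replaced by $-\phi$, that is, when the orientation is reversed.
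\item[(d)] If a compact Lie group with non-abelian identity component acts effectively on $M$ then there is an invariant metric of positive scalar curvature (Lawson and Yau \cite{LY}; for this formulation see \cite{Ha}).
\end{enumerate}

\begin{lem}
Blowing up does not change $\nu$.
\end{lem}
\begin{proof}
As a coboundary for $M\sharp Q$ we can use the boundary connected sum of $V$ with a fixed coboundary of $Q$. So the change in $\nu$ is a universal constant, and we can compute it for $S^{7}=\bR^{7}\cup\{\infty\}$ and $Q=W\cup\{\infty\}$. Use $\sigma_{0}$ and $\Phi_{0}$ outside a small round ball $U$ about $\infty$, with the same positive extension over $U$ in both cases. An extension exists since $\pi_{6}(\bR{\bf P}^{7})=0$.

The involution $\iota[p,q]=[pj,qj]$ of $Y$ changes the sign of every form $\Psi(P,T,\mu)$, and on $\bR^{7}$ it is the map $(x,y)\mapsto(-x,y)$. It commutes with $\iota_{1}$, and it commutes with $\iota_{2}$ up to $y\mapsto-y$. So it acts on each piece $C_{i}$ as $(x,y)\mapsto(-x,\pm y)$ and defines a smooth orientation-reversing involution of $Q$, commuting with the action of $Sp(1)\times Sp(1)$.

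On either manifold let $g$ be an $\iota$-invariant metric. We adjust the $G_{2}$-structure by the positive self-adjoint automorphism of the tangent bundle which makes it induce $g$; outside $U$ it still changes sign under $\iota$. Both $\eta$-invariants in (c) vanish. So $I=2\int s^{*}\psi_{g}$ is an integer and hence, by continuity, is independent of $g$. Taking $g$ as in (d) we have $h({\cal D})=0$, so $\nu=I$ modulo $48$. The complement of $U$ contributes nothing to $I$, by symmetry. Choosing invariant metrics on $S^{7}$ and $Q$ which agree on $U$, we see that the two values of $I$ are equal. \qed
\end{proof}

\begin{thm}
Closed $G_{2}$-structures on $2$-connected manifolds with torsion-free cohomology are birationally equivalent if and only if they have the same $\nu$-invariant. All $48$ values occur.
\end{thm}
\begin{proof}
By Lemma 3, $\nu$ is a birational invariant. If two structures have the same $\nu$ then by (a) their third Betti numbers have the same parity. A blow-up adds $2$ to $b_{3}$, so we can blow up each manifold at least once to make these numbers equal. The manifolds remain $2$-connected with torsion-free cohomology, and $p_{1}/2$ now takes the value $\pm2$ on a $4$-sphere in each. So (b) applies, and then Theorem 1.

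To realise a given value of $\nu$, take a $G_{2}$-structure $\phi_{+}$ with this invariant on $S^{7}$ or $S^{3}\times S^{4}$ and apply Proposition 3, with $\Xi$ a point and $\phi=0$. \qed
\end{proof}

Blow-ups do not affect $H_{2}$, and to change it we bring in conifold transitions. The cone over $Y$ is the $3$-fold ordinary double point. With $\zeta\in\bR/\bZ$, the form $\Psi^{0}=\Psi(P,0,P\,d\zeta)$ is a closed $G_{2}$-structure on the product of this cone with a circle, singular along $P=0$. It is the limit, as $\epsilon\rightarrow0$, of two families of smooth closed $G_{2}$-structures.
\begin{itemize}
\item The {\it small resolution} is $\Psi^{0}+2\epsilon\,d\zeta\wedge\varpi=\Psi(P,\epsilon\zeta,(P+\epsilon)d\zeta)$, on $S^{1}\times S^{2}\times\bR^{4}$. With $\zeta=-\log r$ this is the quotient of $\phi[P+\epsilon\log r]$ on $\{x\neq0\}$ by the map $(x,y)\mapsto(ex,e^{-1/2}y)$, so it is smooth and positive. On this manifold $\Psi^{0}=\phi[P]$ is smooth and exact.
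\item The {\it smoothing} is $\Psi(P,\epsilon T_{*}(P/\epsilon),P\,d\zeta)$, on $S^{1}\times\bR^{3}\times S^{3}$. Here $T_{*}=P-P^{3}$ near $0$, as in (\ref{edge}), while $|T_{*}'|<1$ for $P>0$ and $T_{*}$ is constant for $P\geq1$.
\end{itemize}
Suppose that two families of closed $G_{2}$-structures converge to the same compact space, which has one singular circle. Suppose that they are given by these two models near the circle and converge smoothly elsewhere. Then we say that they are related by a {\it conifold transition}.

\begin{lem}
\begin{enumerate}
\item A conifold transition does not change $\nu$.
\item Let $\phi$ be a closed $G_{2}$-structure on $M$ and let $\Sigma\subset M$ be an embedded copy of $S^{1}\times S^{2}$ whose homology class has infinite order. Then $\phi$ is birationally equivalent to a structure which has a conifold transition to $M'\sharp Q\sharp\dots\sharp Q$. Here $M'$ is obtained from $M$ by replacing a tubular neighbourhood $S^{1}\times S^{2}\times B^{4}$ of $\Sigma$ with $S^{1}\times B^{3}\times S^{3}$.
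\end{enumerate}
\end{lem}
\begin{proof}
The two sides of a transition are joined by the spin cobordism obtained by attaching $S^{1}\times B^{3}\times B^{4}$ to the resolved side. This has Euler characteristic zero. The $3$-form has non-zero integral over $S^{1}\times S^{2}$, so every $4$-dimensional homology class of the cobordism comes from the boundary and the signature is zero. The two structures give an $S^{1}$-invariant unit spinor field on the boundary $S^{1}\times S^{6}$ of the attached piece, and this extends without zeros since $\pi_{6}(S^{7})=0$. This proves the first item.

For the second, the normal bundle of $\Sigma$ is spin and hence trivial. Once orientations are matched, the only obstruction to a homotopy between $\phi$ and the small resolution on a tubular neighbourhood lies in $H^{1}(\Sigma;\bZ/2)$. We remove it by twisting the framing along $S^{1}$. Identify the neighbourhood with $\{P\leq3\}$ and extend the exact form $\Psi^{0}$ from $\{P\leq2\}$ to an exact form on $M$. Now apply Proposition 3 to this form on $M\setminus\{P<1\}$, taking for $\phi_{+}$ the structure $\phi$, deformed to agree with $\Psi^{0}$ near the boundary. We get a closed form $\phi^{0}$ on $M$ which is equal to $\Psi^{0}$ near $\{P\leq1\}$ and is nearly positive away from $\Sigma$.

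Since $[\Sigma]$ has infinite order, $2\,d\zeta\wedge\varpi$ extends from $\{P\leq1\}$ to a closed form $\omega$ on $M$. We can take $\omega$ to vanish on the defects, since these are disjoint balls. For small $\epsilon>0$ the form $\phi^{0}+\epsilon\omega$ is nearly positive, and its resolution is obtained from $\phi$ by homotopies and blow-ups. So this resolution is birationally equivalent to $\phi$, by Lemma 2 and Theorem 1. Let $\epsilon\rightarrow0$, and then insert the smoothing, which agrees with $\Psi^{0}$ for $P\geq\epsilon$. \qed
\end{proof}

\begin{thm}
Two closed $G_{2}$-structures on simply connected manifolds with torsion-free $H^{4}$ are joined by a sequence of birational equivalences and conifold transitions if and only if they have the same $\nu$-invariant.
\end{thm}
\begin{proof}
By Theorem 2 and Lemmas 3 and 4 it is enough to join any such $(M,\phi)$ to a $2$-connected manifold with torsion-free cohomology. Note that $H^{4}(M)\cong H_{3}(M)$. We use induction on the number of generators of $H_{2}(M)$.

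Blow up once, and represent a member $a$ of a minimal generating set by an embedded $2$-sphere. Its normal bundle is trivial, so it thickens to an embedded $B^{2}\times S^{2}$. Let $\Sigma$ be the connected sum, inside $M$, of the boundary $S^{1}\times S^{2}$ with one of the $3$-spheres in $\tilde{D}$. Then $\Sigma$ has intersection number $\pm1$ with one of the $4$-spheres, so Lemma 4 applies. For the same reason $H_{4}(M)\rightarrow H_{4}(M,M\setminus\Sigma)=\bZ$ is onto, so $H_{i}(M\setminus\Sigma)=H_{i}(M)$ for $i\leq3$. The manifold $M'$ is simply connected, and the homology sequence of the pair $(M',M\setminus\Sigma)$ reads
$$ \bZ\stackrel{[\Sigma]}{\longrightarrow}H_{3}(M)\longrightarrow H_{3}(M')\longrightarrow\bZ\stackrel{a}{\longrightarrow}H_{2}(M)\longrightarrow H_{2}(M')\longrightarrow0. $$
The class $[\Sigma]$ is primitive, so $H_{3}(M')$ is torsion-free, and $H_{2}(M')$ has one generator fewer than $H_{2}(M)$. Connected sums with $Q$ affect neither property. \qed
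\end{proof}

Every twisted connected sum has $\nu=24$ (\cite{CN1}, Theorem 1.7). So any two simply connected twisted connected sums with torsion-free $H^{4}$ are joined as in Theorem 3, and if both are $2$-connected they are birationally equivalent.

\

We return to the boundary value problem of \cite{D1}. Let $\hat{\rho}$ be an enhancement of a closed positive $3$-form $\rho$ on $\partial M$, and suppose that $\rho$ extends over $M$ as a $G_{2}$-structure $\phi_{+}$. Near the boundary we can take $\phi_{+}$ to be closed, of the form $\rho+d(t\omega)$, and we can represent $\hat{\rho}$ by a closed form with the same germ. Then Proposition 3 gives a closed $G_{2}$-structure with boundary value $\rho$ on a blow-up of $M$, and by Theorem 1 its birational class depends only on the germ and the relative homotopy class of $\phi_{+}$. So any invariant of closed $G_{2}$-structures which goes beyond topology must fail to be preserved by some deformation or blow-up.

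It remains to ask whether the blow-ups are needed.

\

{\bf Question} {\it For each $v\leq N$, is there a closed $G_{2}$-structure on the ball $D$ itself which agrees with $\sigma_{v}$ near the boundary?}

\

If there is, then Proposition 3 gives a closed $G_{2}$-structure in every cohomology class on every compact spin $7$-manifold, including $S^{7}$. If there is not, then the relative $h$-principle for closed $G_{2}$-structures is false. We have not been able to decide between the two, but there is a heuristic reason to expect the second. Given such a structure, continue it by $\sigma_{v}$ over the rest of $\bR^{7}$. An associative submanifold suitably asymptotic to $\bR^{3}\times\{y\}$ would have volume $8\pi m_{v}^{\infty}(y)$, which is negative for $|y|\leq1$ and $v>\shalf$. Such submanifolds exist for large $|y|$, and a good enough compactness theory should allow them to be continued to all $y$. On $\tilde{D}$ the $3$-spheres have non-zero periods, so closed associative submanifolds can split off, and this argument breaks down.

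\end{document}
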